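# Local Statistics of Random Permutations from Small Cancellation Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choose a solution of an equation $R(\sigma_1,\dots,\sigma_r)=1$ in $S_N$ uniformly at random. When each unknown appears twice in $R$, this is a random cover of a surface. We treat equations, and systems of equations, in which the unknowns appear any bounded number of times.

Precisely, let $\Gamma$ be the fundamental group of a finite 2-complex $K$ with long faces, small overlaps, and boundedly many faces along an edge. Examples include many one-relator groups and lattices in Fuchsian buildings. We prove that $|\mathrm{Hom}(\Gamma,S_N)|\sim|H_2(K;\mathbb F_2)|\,N!^{\,1-\chi(\Gamma)}$, that the local statistics of a uniformly random homomorphism are governed by the Euler characteristics of subgroups, and that the associated representations converge strongly to the regular representation. We also determine the subgroup growth rate of $\langle x_1,\dots,x_r\mid w^m\rangle$ for every non-power $w$ and all large $m$. The main tool is a character inequality, valid in every finite group, which takes the place of the Frobenius formula.

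## 1 Introduction

Consider one equation $R(\sigma_1,\dots,\sigma_r)=1$ in the symmetric group $S_N$. How many solutions does it have, and how many fixed points does $\sigma_1\sigma_2$ have in a random solution? If every unknown appears twice in $R$, the equation describes a surface, and the Frobenius formula counts the solutions. If every unknown appears three times, there is in general no such formula. We show that when the appearances are spread out along $R$, both questions are still answered by Euler characteristics.

More generally, let $\varphi\colon\Gamma\to S_N$ be a uniformly random homomorphism from a finitely generated (f.g.) group. Puder and Zimhoni [PZ22] showed that Euler characteristics of subgroups govern the local statistics of $\varphi$ when $\Gamma$ is a free product of finite, free and orientable hyperbolic surface groups. They asked how far this phenomenon extends. To our knowledge, all groups for which it has been established are assembled from finite, free and Fuchsian groups. Cassidy [Cas26] names two obstacles to treating other relators: the size of $\mathrm{Hom}(\Gamma,S_N)$ is unknown, and the characters of large degree are not under control. We remove both for the following class.

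**Definition 1.1.** Let $K$ be a finite connected 2-complex whose faces are attached along closed edge paths. The steps of such a path are the *sides* of the face. An *interval* is a set of cyclically consecutive sides of one face. We call $K$ *$(k,p,\ell)$-sparse* if:

- **(S1)** at most $k$ sides lie over each edge;
- **(S2)** every face has at least $\ell$ sides, and any $\ell$ consecutive sides lie over distinct edges;
- **(S3)** for any two disjoint intervals of at most $\ell$ sides each, at most $p$ edges lie under both.

These conditions remain true when $\ell$ is decreased.

**Assumption 1.2.** We fix $k,p\ge1$ and put $\ell=100\,k\,3^kp^2$. The complex $K$ is $(k,p,\ell)$-sparse, and $\Gamma=\pi_1(K,o)$ is not cyclic.

Such a complex is aspherical and $\Gamma$ is torsion-free hyperbolic (Section 2).

**Example 1.3.**

1. A presentation complex is sparse if the relators have length at least $\ell$, no relator repeats a generator, each generator lies in at most $k$ relators, and two relators share at most $p$ generators.
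2. Take the vertices of a connected $2k$-regular graph of girth at least $2\ell$ as generators, and read them along an Euler circuit with arbitrary signs. This gives a $(k,1,\ell)$-sparse one-relator presentation in which every generator appears $k$ times.
3. The commutator subgroup of $\langle s_i\ (i\in\mathbb Z/\ell)\mid s_i^k,[s_i,s_{i+1}]\rangle$ acts freely and cocompactly on Bourdon's Fuchsian building [Bou97]. The quotient has a face for each point of $(\mathbb Z/k)^\ell$ and an edge for each coordinate line, so it is $(k,1,\ell)$-sparse. For $k\ge3$ the boundary of this group is the Menger curve.
4. Let $w$ be cyclically reduced and not a proper power, and let $m\ge6$. Fill each relator cycle in the Cayley graph of $\langle x_1,\dots,x_r\mid w^m\rangle$ with one face. An edge lies on at most $|w|$ faces. The presentation is $C'(1/6)$, so faces are embedded and two of them meet, if at all, in a path shorter than $w$. The group is residually finite [Wis04, Ago13], so some finite-index subgroup moves every point by more than $4m|w|$. The quotient by this subgroup is $(|w|,|w|,m|w|)$-sparse.

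The last argument applies to every $C'(1/6)$ presentation whose relators are long enough in terms of the length of the pieces and the number of appearances of each generator.

### 1.1 The number of homomorphisms

**Theorem 1.4.** *Let $\kappa=|H_2(K;\mathbb F_2)|$. Then*
$$|\mathrm{Hom}(\Gamma,S_N)|=\kappa\,N!^{\,1-\chi(\Gamma)}\left(1+O(N^{-1})\right),$$
*and $\Gamma$ has $\kappa N\cdot N!^{\,-\chi(\Gamma)}(1+O(N^{-1}))$ subgroups of index $N$.*

For a closed surface $\kappa=2$, which is the familiar constant.

### 1.2 Fixed points of random permutations

For $H\le\Gamma$, let $\mathrm{fix}_H(N)$ be the number of points fixed by all of $\varphi(H)$, and write $\mathrm{fix}_\gamma=\mathrm{fix}_{\langle\gamma\rangle}$. Every f.g. subgroup of $\Gamma$ has a finite classifying space (Lemma 2.4), and hence an Euler characteristic.

**Theorem 1.5.** *Let $H\le\Gamma$ be f.g. Let $\chi^*$ be the largest Euler characteristic of a f.g. subgroup containing $H$, and let $\mathcal H_H$ be the set of those attaining it. Then $\mathcal H_H$ is finite, and*
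$$\mathbb E[\mathrm{fix}_H(N)]=|\mathcal H_H|\cdot N^{\chi^*}\left(1+O(N^{-1})\right).$$

Theorem 5.1 extends this to joint moments. Let $Z_a$ denote a Poisson variable of mean $a$.

**Corollary 1.6.** *Let $\gamma=\gamma_0^{\,q}\neq1$, where $q\ge1$ and $\gamma_0$ is not a proper power. Then $\mathbb E[\mathrm{fix}_\gamma(N)]$ is the number of divisors of $q$, up to $O(N^{-1})$, and*
$$\mathrm{fix}_\gamma(N)\xrightarrow{\ \mathrm{dis}\ }\sum_{d\mid q}d\,Z_{1/d}$$
*with independent summands. Moreover, if $\gamma_1,\dots,\gamma_t$ generate pairwise non-conjugate maximal cyclic subgroups, then the numbers of $d$-cycles of $\varphi(\gamma_i)$, for $i\le t$ and $d\ge1$, converge jointly to independent Poisson variables of means $1/d$.*

### 1.3 Asymptotic expansion and strong convergence

Let $\mathrm{std}$ be the $(N-1)$-dimensional standard representation of $S_N$, and let $\lambda$ be the regular representation of $\Gamma$.

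**Theorem 1.7.** *For every $\gamma\in\Gamma$, the function $\mathbb E[\mathrm{fix}_\gamma(N)]$ has an asymptotic expansion in integer powers of $N$ with rational coefficients. For every $x\in\mathbb C[\Gamma]$,*
$$\|\mathrm{std}\circ\varphi(x)\|\longrightarrow\|\lambda(x)\|\qquad\text{in probability.}$$

In particular, the Schreier graph of a random action of $\Gamma$ has an asymptotically optimal spectral gap, for every finite generating set.

### 1.4 One-relator groups with torsion

By Example 1.3(4), a one-relator group with high enough torsion has a finite-index subgroup to which the results above apply. For the group itself we prove the following.

**Theorem 1.8.** *Let $r\ge2$, and let $1\ne w\in\mathbf F_r$ not be a proper power. For every $m\ge m_0(w)$, the number of subgroups of index at most $N$ in $\langle x_1,\dots,x_r\mid w^m\rangle$ is*
$$N!^{\,r-1-1/m}\,e^{O(N)}.$$

The exponent is again minus the Euler characteristic. The threshold must depend on $w$. Indeed, $\langle x,y\mid(x^ay^a)^m\rangle$ maps onto $C_a*C_a$, whose exponent $1-2/a$ (see [LS04]) is larger when $a>2m$.

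### 1.5 Overview of the paper

**Outline of the proofs.** Let $V$ and $E$ be the vertex and edge sets of $K$. Let $R_1,\dots,R_L$ be the boundary paths of the faces, each read from a fixed corner. For a group $G$ and $\sigma\in G^E$, write $R_j(\sigma)$ for the product along $R_j$. All our results rest on one inequality.

**Theorem 1.9.** *Let $G$ be a finite group, let $\sigma\in G^E$ be uniform, and let $\psi_1,\dots,\psi_L$ be irreducible characters of $G$. For all functions $h_e\colon G\to\mathbb C$ with $|h_e|\le1$,*
$$\Big|\mathbb E\Big[\prod_{e\in E}h_e(\sigma_e)\prod_{j=1}^L\psi_j(R_j(\sigma))\Big]\Big|\le\prod_{j=1}^L\psi_j(1)^{-3}.$$

To prove it, we cut the faces into blocks and color the blocks with three colors. Two colors supply the test functions in a Cauchy–Schwarz inequality. The third supplies a kernel, whose norm is computed by Schur orthogonality.

For $G=S_N$, the inequality leaves only characters of polynomial degree in the expansion of the condition $R_j(\sigma)=1$. Their contribution is a finite sum over graphs, which we bound by small cancellation. The outcome is that a suitably "saturated" complex $Y$ embeds about $N^{\chi(Y)}$ times, on average, in a random cover. A growth process reduces all fixed point counts to saturated complexes.

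**Paper organization.** Section 2 contains the combinatorics of sub-covers, and Section 3 proves Theorem 1.9. Section 4 computes the expected number of embeddings and proves Theorem 1.4. Section 5 proves Theorem 1.5 and Corollary 1.6. Sections 6 and 7 prove Theorems 1.7 and 1.8. Section 8 lists open questions.

**Notation.** We write $[N]=\{1,\dots,N\}$ and $(N)_t=N(N-1)\cdots(N-t+1)$. Permutations are composed in the order of the path. Implied constants never depend on $N$.

### 1.6 Related works

**Counting and local statistics.** The analog of Corollary 1.6 is due to Nica [Nic94] for free groups, and to Magee and Puder [MP23] and [PZ22] for surface groups. Cassidy [Cas26] gives another approach to surface groups, and reports forthcoming work of Klukowski on Fuchsian groups. Subgroup growth of Fuchsian groups was determined in [LS04, MS07], using exact character formulas. We take sub-covers and resolutions from [MP23, PZ22].

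**Strong convergence.** Uniformly random permutation representations converge strongly for free groups [BC19], orientable surface groups [MPvH25] and free products of finite groups [BJ26]. We use the criterion of [MPvH25], which builds on the polynomial method of [CGTV24], and we follow their scheme for verifying it.

**Characters and word maps.** For characters of $S_N$ of polynomial degree, Ta Shma [TS26] bounds word integrals using alternating stackings. An alternation count also drives Theorem 1.9, but here it applies to all characters of all finite groups. The Cauchy–Schwarz step is in the spirit of Gowers [Gow08]. Centering the entries of permutation matrices, as in Section 4, is a device familiar from [Bor20].

**Small cancellation.** Our growth process is a variant of the perimeter method of McCammond and Wise [MW05], and Lemma 2.4 is a result of the kind that they prove.

## 2 The complex $K$, its covers and sub-covers

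Put $\omega=k(p+1)$ and $\varepsilon=(p+1)/\ell$. Our choice of $\ell$ gives $\ell\ge140k\omega$ and $3\varepsilon(1+\omega)<1/10$. We often use the following fact:
$$\text{two distinct intervals of }p+1\text{ sides never lie over the same edges.}\tag{2.1}$$
Indeed, disjoint ones would violate (S3), and the union of overlapping ones would violate (S2).

Hence $\langle E\mid R_1,\dots,R_L\rangle$, which presents $\Gamma*\mathbf F_{|V|-1}$, is a $C'(\varepsilon)$ presentation without proper powers or repeated relators. It follows that $K$ is aspherical and $\Gamma$ is torsion-free hyperbolic. Greendlinger's lemma also applies: a nontrivial reduced null-homotopic closed path has a subpath running along more than the fraction $1-3\varepsilon$ of the boundary of some face. See [LyS77, Ch. V] and [BH99].

### 2.1 Sub-covers

**Definition 2.1.** A *sub-cover* $Y$ is a finite subcomplex of a covering space of $K$, together with its map to $K$. It may be empty or disconnected.

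An *arc* is a lift of an interval. It belongs to a unique face of the ambient cover. A *window* is an arc of length $p+1$, so an edge lies in at most $\omega$ windows. An arc is *open* in $Y$ if its edges lie in $Y$ but its face does not. This depends only on the map $Y\to K$.

We call $Y$ *saturated* if it has no open arc of length $7\omega$. Let $\Psi(Y)$ be the number of open windows, and set
$$\Theta(Y)=\Psi(Y)+6\omega\,\chi(Y).$$

Let $\mathbb E^{\mathrm{emb}}_Y(N)$ be the expected number of embeddings of $Y$, over $K$, into the $N$-sheeted cover defined by $\varphi$. The following theorem is proved in Section 4.

**Theorem 2.2.** *Every sub-cover satisfies $\mathbb E^{\mathrm{emb}}_Y(N)=O(N^{\Theta(Y)/6\omega})$. If $Y$ is saturated, then $\mathbb E^{\mathrm{emb}}_Y(N)=N^{\chi(Y)}(1+O(N^{-1}))$.*

When a finite graph contains the 1-skeleton of $Y$, we call its other cells *new*. Let $g$ be the number of new edges minus the number of new vertices, and let $n_v$ be the number of new half-edges at $v$. Then
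$$g=\sum_{v\in Y}\frac{n_v}{2}+\sum_{v\notin Y}\frac{n_v-2}{2}.\tag{2.2}$$
A vertex of $Y$, or a new vertex with $n_v\ge3$, contributes at least $n_v/6$. Any new vertex with $n_v\ge1$ contributes at least $n_v/6-2/3$.

### 2.2 Growth and cores

A *growth step* adds to $Y$, inside an ambient cover, the closed face of an open arc of length $7\omega$.

**Lemma 2.3.** *A growth step lowers $\Theta$ by at least $1$.*

*Proof.* Let $f$ be the added face. The Euler characteristic changes by $1-g$. Call a vertex *branching* if it lies in $Y$ or has degree at least $3$. New vertices have degree at least $2$, so by (2.2) at most $6g$ new edges have a branching endpoint.

Every newly open window contains such an edge. Otherwise it would consist of new edges with endpoints of degree $2$. The boundary of $f$ would then run along the whole window, contrary to (2.1). So at most $6g\omega$ windows become open, while at least $7\omega-p$ cease to be open. Thus $\Theta$ changes by at most $p-\omega\le-1$. ∎

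**Lemma 2.4.**

1. *Each component of a saturated sub-cover is aspherical and $\pi_1$-injects into $K$.*
2. *Let $X$ be a cover with finitely many components, each with f.g. fundamental group. Every finite subcomplex of $X$ lies in a saturated sub-cover whose inclusion in $X$ is a homotopy equivalence.*

*Proof.* Call $Y$ *firm* if no open arc covers more than the fraction $1-3\varepsilon$ of its face. Saturated sub-covers are firm. If $Y$ is firm, Greendlinger's lemma lets us contract inside $Y$ any loop of $Y$ that is null-homotopic in $K$. So the universal cover of a component of $Y$ embeds in the contractible 2-complex $\widetilde K$. It therefore has $H_2=0$ and is contractible. This proves (1).

For (2), enlarge the subcomplex until it meets each component of $X$ in a connected, $\pi_1$-surjective piece. Now perform growth steps, always preferring a face that violates firmness. Adding such a face, with $n$ sides, closes at least $(1-3\varepsilon)n-p$ windows and opens at most $3\varepsilon n\omega$. So it lowers $\Psi$.

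If the process never stopped, it would therefore pass through infinitely many firm stages. These are all homotopy equivalent to $X$, so $\Theta$ is bounded below on them. This contradicts Lemma 2.3. The last stage is the required sub-cover. ∎

### 2.3 Strands

Let $Y$ be a sub-cover. Let $U$ be a graph over the 1-skeleton of $K$, not necessarily immersed, that is the union of the 1-skeleton of $Y$ and $d$ paths called *strands*. Each strand lies over some $R_j$ and need not be closed. We require:

$(*)$ Among the strands over $R_j$ and the boundary paths of the faces of $Y$ over $R_j$, no two are at the same vertex at the same time.

A new edge is *lonely* if it is traversed only once, and no other edge of $U$ over the same edge of $K$ has the same initial vertex or the same terminal vertex. Let $u$ be the number of lonely edges.

**Lemma 2.5.** *We have $g+u/2\ge d-\Psi(Y)/6\omega$. If $Y$ is saturated, then $g+u/2\ge2d$.*

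*Proof.* Call a vertex *plain* if it is new, has degree $2$, and is not an end of a strand. Call a new edge *marked* if it is lonely or has an endpoint that is not plain. Let $M$ be the number of marked edges. Strands do not backtrack and have at most $2d$ ends, so (2.2) gives
$$g+u/2\ge M/6-4d/3.\tag{2.3}$$

We claim that every subpath $W$ of length $p+1$ of a strand either lies in $Y$ or contains a marked edge. If not, all edges of $W$ are new and all its vertices are plain. Let $e$ be its first edge. By (S2), the edges adjacent to $e$ lie over other edges of $K$. Since $e$ is not lonely, it is traversed a second time, and by $(*)$ this traversal lies over a different side. The strand making it cannot stop or turn off at a plain vertex, so it follows all of $W$. This contradicts (2.1).

By $(*)$, each edge is traversed at most $k$ times, and the subpaths $W$ that lie in $Y$ are distinct open windows. Hence $M\ge(d(\ell-p)-\Psi(Y))/\omega$. Since $\ell-p\ge14\omega$, the first assertion follows from (2.3).

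If $Y$ is saturated, no $7\omega$ consecutive edges of a strand lie in $Y$, so by the claim they include a marked edge. Then $M\ge d\lfloor\ell/7\omega\rfloor/k\ge20d$, and (2.3) gives the second assertion. ∎

**Lemma 2.6.**

1. *Let $Y\subseteq Y'$ be sub-covers such that $Y$ is saturated and meets every component of $Y'$. Then $\chi(Y')\le\chi(Y)$, with equality only if the inclusion is a homotopy equivalence.*
2. *A nontrivial f.g. subgroup $J\le\Gamma$ has $\chi(J)\le0$, with equality exactly when $J\cong\mathbb Z$.*

*Proof.* As long as some edge outside $Y$ lies on exactly one side of a face of $Y'$, collapse that face across it. This preserves the homotopy type. Suppose $d$ faces outside $Y$ remain, and let $Y''$ be the union of $Y$ with their closures. Their boundaries are strands with no lonely edge, so
$$\chi(Y'')=\chi(Y)-g+d\le\chi(Y)-d.$$
The collapsed complex is $Y''$ with a graph attached, and each of its components meets $Y''$. So its Euler characteristic is at most $\chi(Y'')$, with equality only if it deformation retracts to $Y''$. This proves (1).

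For (2), let $Y'$ be a finite core, as in Lemma 2.4, of the cover corresponding to $J$, and take $Y=\emptyset$. The same argument shows that either $Y'$ collapses to a graph or $\chi(Y')\le-1$. ∎

In particular $\chi(\Gamma)\le-1$.

## 3 The character inequality

**Lemma 3.1.** *Let $\tau$ and $\tau'$ be tuples of variables, all independent and uniform in finite groups. For each $B$ in a finite set, let $f_B$ be an entry of the matrix $\rho_B(g_B)$. Here $\rho_B$ is an irreducible unitary representation of degree $d_B$, and $g_B$ is a product of constants, variables and inverses of variables. Assume that no variable appears twice in all the $g_B$ together. Split the sequence of variables in $g_B$ into maximal runs from the same tuple, and let $s_B$ be the number of runs. If $|A|,|A'|\le1$, then*
$$\Big|\mathbb E\Big[A(\tau)A'(\tau')\prod_Bf_B\Big]\Big|\le\prod_Bd_B^{-s_B/2}.$$

*Proof.* View $f_B$ as the kernel of an operator from $L^2$ of its $\tau'$-variables to $L^2$ of its $\tau$-variables. Operator norms multiply under tensor products. So it suffices to bound this norm by $d^{-s/2}$, where $d=d_B$ and $s=s_B$. This is clear if $s=0$.

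Otherwise write $g_B=g_1\cdots g_s$, where the $g_i$ are independent, uniform, and depend alternately on $\tau$ and on $\tau'$. Multiplying out the matrices gives
$$f_B=\sum_{\mathbf i}\alpha_{\mathbf i}(\tau)\,\beta_{\mathbf i}(\tau'),\qquad\mathbf i\in[d]^{s-1},$$
where $\alpha_{\mathbf i}$ and $\beta_{\mathbf i}$ are products of entries of the $\rho_B(g_i)$. Each summation index occurs in one factor of $\alpha_{\mathbf i}$ and in one factor of $\beta_{\mathbf i}$. By Schur orthogonality the $\alpha_{\mathbf i}$ are pairwise orthogonal, so are the $\beta_{\mathbf i}$, and $\|\alpha_{\mathbf i}\|_2\|\beta_{\mathbf i}\|_2=d^{-s/2}$. Hence the norm is $d^{-s/2}$. ∎

*Proof of Theorem 1.9.* Cut the $j$th face into $n_j\ge1$ intervals, called *blocks*, of lengths between $\ell/2$ and $\ell$. For a block $B$ of this face put $d_B=\psi_j(1)$. The trace $\psi_j(R_j(\sigma))$ is a sum of $\psi_j(1)^{n_j}$ products of matrix entries $f_B$, one for each block. It therefore suffices to prove
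$$\Big|\mathbb E\Big[\prod_eh_e\prod_Bf_B\Big]\Big|\le\prod_Bd_B^{-4}.\tag{3.1}$$

Give each block a color in $\{0,1,2\}$ and each edge a label in $\{1,2\}$. Call an edge *active* if exactly one block through it has color $0$, and the color of every other block through it equals its label. Let $\tau$ and $\tau'$ consist of the $\sigma_e$ for the active edges of labels $1$ and $2$, respectively, and condition on all other $\sigma_e$.

Blocks of color $1$ now depend only on $\tau$, and blocks of color $2$ only on $\tau'$. We absorb these, together with the $h_e$, into $A$ and $A'$. Lemma 3.1 bounds the left side of (3.1) by $\prod_Bd_B^{-s_B/2}$. Here $s_B$ is the number of runs in the sequence of labels of the active edges of $B$ if $B$ has color $0$, and $s_B=0$ otherwise.

Now choose the colors and labels independently and uniformly. Each edge of $B$ lies in at most $k-1$ other blocks, and each of these shares at most $p$ edges with $B$. So we can greedily choose at least $\ell/2kp$ edges of $B$, no two of which lie in another common block.

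Given that $B$ has color $0$, these edges are active independently, each with probability at least $3^{1-k}$. Given which of them are active, their labels are independent and uniform. A random binary string of length $n$ has on average at least $n/2$ runs, and passing to a subsequence cannot add runs. Thus
$$\mathbb E[s_B]\ge\frac13\cdot\frac12\cdot3^{1-k}\cdot\frac{\ell}{2kp}\ge8.\tag{3.2}$$
So some choice has $\sum_Bs_B\log d_B\ge8\sum_B\log d_B$, which gives (3.1). ∎

## 4 Sub-covers of $K$: expectations

An element $\sigma\in S_N^E$ defines a cover of the 1-skeleton of $K$, with every fiber labeled by $[N]$. It extends to a cover of $K$ exactly when all $R_j(\sigma)=1$. Each homomorphism $\Gamma\to S_N$ arises from $N!^{\,|V|-1}$ such elements.

Let $\delta=\sum_\psi\psi(1)\psi$ be the regular character of $S_N$, and put
$$\Phi(h)=\mathbb E_\sigma\Big[h(\sigma)\prod_j\delta(R_j(\sigma))\Big]$$
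for uniform $\sigma$. Then
$$|\mathrm{Hom}(\Gamma,S_N)|=N!^{\,1-\chi(K)}\Phi(1),\tag{4.1}$$
and the mean of $h$ over random covers of $K$ is $\Phi(h)/\Phi(1)$.

### 4.1 Characters of large degree

The *level* of a Young diagram is its number of boxes outside the first row. Let $\delta_b$ be the part of $\delta$ coming from levels at most $b$. Define $\Phi_b$ in the same way as $\Phi$, with $\delta_b$ in place of $\delta$. We use the fact that
$$\zeta_N:=\sum_\psi\psi(1)^{-1}$$
is bounded in $N$ [LS04, Thm. 1.1].

**Lemma 4.1.** *Let $N$ be large and $1\le b\le N^{1/4}$. Let $h$ be the indicator that the cover defined by $\sigma$ contains a given set of at most $b$ labeled edges. Then*
$$\Phi(h)=\kappa\,\Phi_b(h)+O(N^{-b/4}),$$
*where the constant and the threshold for $N$ depend only on $K$.*

*Proof.* Write $\delta=\delta_b+\mathrm{sgn}\cdot\delta_b+\delta'$. A diagram occurring in $\delta'$ has more than $b$ boxes outside its first row, and also outside its first column. After transposing if necessary, it contains a diagram with a first row of length $n=\lceil\sqrt N\rceil$ and $b$ further boxes. This smaller diagram has at least $\binom nb$ standard tableaux: put $1,\dots,b$ at the start of the first row, and choose freely which $b$ other numbers go below it.

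So every character in $\delta'$ has degree at least $\binom nb\ge N^{b/4}$. Since $h$ is a product over edges of $K$, Theorem 1.9 shows that the terms involving $\delta'$ contribute at most $L\zeta_N^LN^{-b/4}$.

The remaining terms are indexed by the set $T$ of faces twisted by the sign. The twist equals $\prod_{e\in\partial T}\mathrm{sgn}(\sigma_e)$, where $\partial T$ is the boundary modulo $2$. The rest of the integrand is a polynomial of degree at most $(k+1)b\le N-2$ in the entries of each permutation matrix $\sigma_e$. Such a polynomial is orthogonal to the sign, because each monomial is invariant under multiplication by some transposition. So only the $\kappa$ sets with $\partial T=0$ contribute, and each contributes $\Phi_b(h)$. ∎

### 4.2 Characters of small degree

**Lemma 4.2.** *Let $\sigma\in S_N$ be uniform, and let $P$ be a partial bijection, viewed as a set of pairs. Consider a finite list of pairs $(a_i,b_i)$, containing $n$ distinct pairs outside $P$. Suppose that $u$ of these $n$ pairs appear only once, and share neither their first nor their second coordinate with another pair of the list or of $P$. Then*
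$$\mathbb E\Big[\mathbf 1_{P\subseteq\sigma}\prod_i\big(\mathbf 1_{\sigma(a_i)=b_i}-\tfrac1N\big)\Big]=O\big(N^{-|P|-n-u/2}\big),$$
*with a constant depending only on $|P|$ and the length of the list.*

*Proof.* Each pair in $P$ contributes a bounded factor. Each of the $n-u$ non-special pairs outside $P$ contributes a bounded multiple of its indicator, plus a constant that is $O(1/N)$. After expanding these, it suffices to treat a list consisting of the $u$ special pairs alone, with $P$ replaced by a larger partial bijection of some size $c$. The expectation is then
$$\sum_{i=0}^u\binom ui\frac{(-1/N)^{u-i}}{(N)_{c+i}}.$$
This is $N^{-c-u}$ times the $u$th finite difference, at $y=c$, of
$$\frac{N^y}{(N)_y}=\prod_{i<y}\Big(1-\frac iN\Big)^{-1}.$$
The coefficient of $N^{-t}$ in this product is a polynomial in $y$ of degree $2t$. The difference therefore kills all terms with $2t<u$. ∎

Let $Y$ be a sub-cover with $v$ vertices, $e$ edges and $f$ faces. Label its vertices injectively within each fiber. Let $\mathbf 1_Y$ be the indicator that the cover defined by $\sigma$ contains the resulting labeled edges.

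**Proposition 4.3.** *For fixed $b\ge f$ we have $\Phi_b(\mathbf 1_Y)=O(N^{f-e+\Psi(Y)/6\omega})$. If $Y$ is saturated, then $\Phi_b(\mathbf 1_Y)=N^{f-e}(1+O(N^{-1}))$.*

*Proof.* Let $f_j$ be the number of faces of $Y$ over $R_j$. Let $\Omega_{j,t}\subseteq[N]$ be the set of labels that their boundary paths do not occupy at time $t$. When $\mathbf 1_Y=1$, the $t$th letter of $R_j$ maps $\Omega_{j,t-1}$ onto $\Omega_{j,t}$, and $R_j(\sigma)$ fixes every point outside $\Omega_{j,0}$.

The restriction of $\delta$ to $\mathrm{Sym}(\Omega_{j,0})$ is $(N)_{f_j}$ times the regular character. By the branching rule, the restriction of $\delta_b$ is therefore $\sum_\mu c_\mu\psi_\mu$, over diagrams $\mu$ of level at most $b$, where
$$0\le c_\mu\le(N)_{f_j}\psi_\mu(1).$$
Equality holds for the trivial character, since $b\ge f_j$. Taking the trivial character for every $j$ gives the main term
$$\mathbb E_\sigma[\mathbf 1_Y]\prod_j(N)_{f_j}=N^{f-e}(1+O(N^{-1})).$$

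Consider any other choice $(\mu_j)$, with levels $d_j$ and $d=\sum_j d_j\ge1$. Its coefficient is $O(N^{f+d})$. By Young's rule, the representation $\mu_j$ occurs in the space of functions on distinct $d_j$-tuples from $\Omega_{j,0}$, but not in the corresponding space for $(d_j-1)$-tuples. Let $Q_j$ be the orthogonal projection onto one copy of it. Its entries have modulus at most $1$.

Extend the functions in this copy by zero to $[N]^{d_j}$. They sum to zero along each coordinate, and this remains true after applying permutations. On such functions a permutation matrix acts exactly as it does after subtracting $1/N$ from all its entries. Write $\sigma_{j,t}$ for the $t$th letter of $R_j(\sigma)$, and $n=|R_j|$. When $\mathbf 1_Y=1$ we obtain
$$\psi_{\mu_j}(R_j(\sigma))=\sum_{a^0,\dots,a^n}Q_j(a^0,a^n)\prod_{t=1}^n\prod_{i=1}^{d_j}\Big(\mathbf 1_{\sigma_{j,t}(a_i^{t-1})=a_i^t}-\frac1N\Big),$$
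where $a^t$ ranges over the distinct $d_j$-tuples from $\Omega_{j,t}$.

A term in the product of these sums over $j$ is a system of $d$ labeled strands satisfying $(*)$. There are boundedly many isomorphism types of such systems relative to $Y$. Each type has at most $N$ choices of label for each new vertex. Applying Lemma 4.2 to each of the independent permutations $\sigma_e$, we find that a type contributes $O(N^{-e-g-u/2})$.

Including the coefficient, this is $O(N^{f-e}\cdot N^{d-g-u/2})$. By Lemma 2.5, the last exponent is at most $\Psi(Y)/6\omega$ in general, and at most $-d\le-1$ if $Y$ is saturated. ∎

*Proof of Theorem 2.2.* Take $b$ fixed and large in Lemma 4.1. Proposition 4.3 then also holds for $\Phi/\kappa$ in place of $\Phi_b$. For $Y=\emptyset$ this says that $\Phi(1)=\kappa(1+O(N^{-1}))$. In a cover of $K$, an embedding of the 1-skeleton of $Y$ extends uniquely over its faces. There are $N^v(1+O(N^{-1}))$ labelings of the vertices, so
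$$\mathbb E^{\mathrm{emb}}_Y(N)=N^v\big(1+O(N^{-1})\big)\,\Phi(\mathbf 1_Y)/\Phi(1).$$
Both assertions follow. ∎

*Proof of Theorem 1.4.* The estimate for $\Phi(1)$ and (4.1) give the formula for $h_N=|\mathrm{Hom}(\Gamma,S_N)|$. Since $\chi(\Gamma)\le-1$, the proportion of intransitive actions is at most
$$\sum_{1\le i\le N/2}\binom Ni\frac{h_ih_{N-i}}{h_N}=O\Big(\sum_{1\le i\le N/2}\binom Ni^{\chi(\Gamma)}\Big)=O(N^{-1}).$$
Each subgroup of index $N$ corresponds to $(N-1)!$ transitive actions. ∎

## 5 The limit distribution of $\mathrm{fix}_\gamma(N)$

Fix f.g. subgroups $H_1,\dots,H_t\le\Gamma$. A *marked cover* is a cover $X$ of $K$ with points $o_1,\dots,o_t$ over $o$, such that $H_i$ fixes $o_i$, and every component contains a marked point and has f.g. fundamental group. Let $\chi(X)$ be the sum of the Euler characteristics of these groups. It is an integer and is at most $t$, so it has a maximum $\chi^*$.

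**Theorem 5.1.** *The number $c$ of isomorphism classes of marked covers with $\chi(X)=\chi^*$ is finite, and*
$$\mathbb E\Big[\prod_i\mathrm{fix}_{H_i}(N)\Big]=c\,N^{\chi^*}\left(1+O(N^{-1})\right).$$

The case $t=1$ is Theorem 1.5.

*Proof.* Let $Y_0$ be a disjoint union of $t$ bouquets of edge loops, mapping to $K$, where the $i$th bouquet spells generators of $H_i$. The product in the theorem counts the lifts of $Y_0$ to the random cover.

Given a lift to any cover, start from its image and perform growth steps. At each stage $Y$, choose the open arc by a rule that depends only on the isomorphism type of $Y_0\to Y$. Stop when $Y$ is saturated, or after $n$ steps. The possible outcomes $Y_0\to Y$ form a finite set $\mathcal R$.

If an outcome $Y$ is embedded in any cover, the process in that cover repeats the run inside $Y$ and returns this embedding. So every lift factors uniquely as an element of $\mathcal R$ followed by an embedding, and
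$$\mathbb E\Big[\prod_i\mathrm{fix}_{H_i}(N)\Big]=\sum_{Y\in\mathcal R}\mathbb E_Y^{\mathrm{emb}}(N).\tag{5.1}$$
There are finitely many possible images of $Y_0$. By Lemma 2.3 we may fix $n$ so large that $n$ steps always lead to $\Theta\le6\omega(\chi^*-1)$. By Theorem 2.2, the unsaturated outcomes then contribute $O(N^{\chi^*-1})$ to (5.1).

Let $Y$ be a saturated outcome. Let $\widehat Y$ be the marked cover whose components correspond to the fundamental groups of the components of $Y$. The lift $Y\to\widehat Y$ is injective, because an embedding of $Y$ in a cover factors through it. By Lemma 2.4(1) it is a homotopy equivalence, so $\chi(Y)\le\chi^*$. Running the process in $\widehat Y$ recovers $Y$, so distinct outcomes give distinct marked covers.

Conversely, let $X$ be a marked cover with $\chi(X)=\chi^*$. By Lemma 2.4(2), the image of $Y_0$ lies in a saturated core $Y'$ of $X$. The growth process cannot leave $Y'$. Run without a time limit, it therefore ends at a saturated $Y\subseteq Y'$. Lemma 2.6 gives
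$$\chi^*=\chi(Y')\le\chi(Y)=\chi(\widehat Y)\le\chi^*.$$
So equality holds, and the same lemma shows that $X=\widehat Y$. As $\Theta(Y)\ge6\omega\chi^*$, the run took fewer than $n$ steps, and $Y\in\mathcal R$.

Thus exactly $c$ saturated outcomes have Euler characteristic $\chi^*$, and the others have smaller Euler characteristic. Theorem 2.2 and (5.1) finish the proof. ∎

*Proof of Corollary 1.6.* Suppose all the $H_i$ are infinite cyclic. By Lemma 2.6(2) we have $\chi^*=0$, and $c$ counts the marked covers whose components all have infinite cyclic groups.

Form a random $\Gamma$-set $\Omega$ as follows. For each conjugacy class of infinite cyclic subgroups $J$, take an independent Poisson number of copies of $\Gamma/J$, with mean $1/[N_\Gamma(J):J]$. The automorphism group of $\Gamma/J$ has order $[N_\Gamma(J):J]$. The formula for Poisson factorial moments therefore shows that every finite union of such orbits has, on average, exactly one embedding in $\Omega$. Sorting tuples of fixed points by the orbits that they generate, we see that the corresponding joint moment for $\Omega$ is also $c$.

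In a torsion-free hyperbolic group, each nontrivial element lies in a unique maximal cyclic subgroup, and this subgroup is malnormal. So $\gamma_0^{\,q}$ has fixed points only on the orbits $\Gamma/\langle\gamma_0^{\,d}\rangle$ with $d\mid q$. It has $d$ fixed points on such an orbit, and the number of these orbits is $Z_{1/d}$.

These limit laws have finite exponential moments. The method of moments gives joint convergence of any finite collection of the $\mathrm{fix}_\gamma$. The assertion about cycles follows by Möbius inversion. ∎

## 6 Asymptotic expansion and strong convergence

We use the following criterion, in which $\mathrm{tr}$ is the normalized trace and $|\gamma|$ is word length.

**Theorem 6.1** ([MPvH25, Thm. 1.5]). *Let $\pi_n$ be random $n$-dimensional unitary representations of a f.g. group. Assume the following.*

1. *There are a constant $C$ and real functions $u_i$ on the group, with $u_0(\gamma)=\mathbf 1_{\gamma=1}$, such that*
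$$\Big|\mathbb E[\mathrm{tr}\,\pi_n(\gamma)]-\sum_{i<q}u_i(\gamma)n^{-i}\Big|\le(Cq)^{Cq}n^{-q}$$
*whenever $q\ge|\gamma|$ and $n\ge Cq^C$.*
2. *The linear extension of $u_1$ satisfies $\limsup_{t\to\infty}|u_1(x^t)|^{1/t}\le\|\lambda(x)\|$ for every self-adjoint $x$ in the group algebra.*

*Then for every $x$ in the group algebra, $\|\pi_n(x)\|\le\|\lambda(x)\|+o(1)$ with probability $1-o(1)$.*

We take $n=N-1$ and $\pi_n=\mathrm{std}\circ\varphi$.

### The effective expansion

Here constants depend only on $K$ and the generating set. Let $q\ge\max(1,|\gamma|)$, and represent $\gamma$ by a closed path of length at most $C_1q$. Then $\mathrm{fix}_\gamma$ is a sum of at most $N^{C_1q}$ indicators of the kind in Lemma 4.1. Take $b=8C_1q$, with $C_1$ a positive integer, and put $T_\gamma(N)=\Phi_b(\mathrm{fix}_\gamma)/N$. For $N\ge Cq^4$, Lemma 4.1 gives
$$T_\gamma=O(1),\qquad T_1=1+O(N^{-1}),\qquad\frac{\mathbb E[\mathrm{fix}_\gamma(N)]}{N}=\frac{T_\gamma}{T_1}+O(N^{-q}).\tag{6.1}$$

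For $N\ge2b$, a character of level at most $b$ is a polynomial in the numbers $\mathrm{fix}(\pi^i)$. This polynomial has rational coefficients independent of $N$, and has degree at most $b$ when $\mathrm{fix}(\pi^i)$ is given weight $i$ [Mac95, §I.7]. In particular the degree of the character is a polynomial in $N$.

So $NT_\gamma$ is a combination, with coefficients in $\mathbb Q[N]$, of expected products of fixed point counts for uniform $\sigma$. The paths in each product cross any edge at most $a=C_1q+kb$ times. Summing over the possible images of these paths in the cover, we see that each expectation is a polynomial in $N$ divided by $(N)_a^{|E|}$. Since $T_\gamma$ is bounded as $N\to\infty$, it follows that
$$T_\gamma=\frac{A_\gamma(z)}{\prod_{i<a}(1-iz)^{|E|}},\qquad z=\frac1N,$$
where $A_\gamma\in\mathbb Q[z]$ has degree at most $D=a|E|+1=O(q)$. Also $A_1(0)=1$.

Choose an integer $N_0=Cq^4\ge2D^2$. By (6.1), $A_\gamma$ is $O(1)$ at the points $1/N$ with $N\ge N_0$. Every point of $[0,1/N_0]$ is within $1/2N_0^2$ of one of them. Markov's inequality for polynomials on this interval reads
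$$\|A'\|_\infty\le2D^2N_0\|A\|_\infty.$$
It shows first that $\|A_\gamma\|_\infty=O(1)$, and then that $|A_\gamma^{(i)}(0)|=O((2D^2N_0)^i)$. Hence, on a complex disc $|z|\le cq^{-6}$, we have $A_\gamma=O(1)$ and $|A_1|\ge1/2$. So $A_\gamma/A_1$ is holomorphic and bounded there.

Put $y=1/n$, so that $z=y/(1+y)$. By (6.1),
$$\mathbb E[\mathrm{tr}\,\pi_n(\gamma)]=(1+y)\frac{A_\gamma(z)}{A_1(z)}-y+O(n^{-q}).$$
Cauchy's estimates bound the Taylor remainder of order $q$ in $y$ by $O((Cq^6/n)^q)$, for $n\ge Cq^6$. The Taylor coefficients of order less than $q$ are rational. They do not depend on $q$, by uniqueness of asymptotic expansions. This proves the first assertion of Theorem 1.7. Together with Corollary 1.6 it gives condition (1), with
$$u_1(\gamma)=\#\{(v,j):v\ne1,\ j\ge2,\ v^j=\gamma\}.$$

### Proper powers

Condition (2) for this function was proved for surface groups in [MPvH25], and extended to hyperbolic groups by de la Salle (see [MPvH25, §1.3]). We recall the argument. The reduction to nonnegative coefficients is from [MdlS24].

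Let $x_1,\dots,x_t$ come from a fixed finite set of elements of $\mathbb C[\Gamma]$ with nonnegative coefficients. We claim that
$$u_1(x_1\cdots x_t)\le Ct^C\prod_i\|\lambda(x_i)\|.\tag{6.2}$$

We use a standard property of torsion-free hyperbolic groups. Each $v\ne1$ can be written as $aha^{-1}$ so that, for all $j\ge1$, the concatenation of geodesics labeled $a,h,\dots,h,a^{-1}$, with $j$ copies of $h$, is a quasi-geodesic with uniform constants. (Take $h$ shortest in the conjugacy class, and take $a$ to be a vertex nearest to $1$ on the corresponding $v$-invariant periodic line.)

Expand $x_1\cdots x_t$ as a sum over walks of $t$ bounded steps. If a walk ends at $v^j$, then $j=O(t)$. By the Morse lemma and [BH99, III.H.1.6], the walk visits in order points
$$az_1,\quad ahz_2,\quad ah^2z_3,\quad ah^jz_4,\qquad\text{with }|z_i|=O(\log t).$$
There are polynomially many choices for $j$, the $z_i$ and the four times. Fix these, and let $y_0,\dots,y_4$ be the resulting subproducts of $x_1\cdots x_t$. Their contribution is at most
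$$\sum_{a,h}y_0(az_1)\,y_1(z_1^{-1}hz_2)\,y_2(z_2^{-1}hz_3)\,y_3(z_3^{-1}h^{j-2}z_4)\,y_4(z_4^{-1}a^{-1}).$$
Bound $y_3$ by its supremum, and apply Cauchy–Schwarz in $a$ and in $h$. The sum is at most $\prod_i\|y_i\|_2\le\prod_i\|\lambda(y_i)\|$. This proves (6.2).

For general $x$, let $|x|$ be obtained by taking absolute values of the coefficients. The rapid decay property [dlH88] gives
$$\big\|\lambda(|x^i|)\big\|\le Ci^C\|x^i\|_2\le Ci^C\|\lambda(x)\|^i.$$
Apply (6.2) to products of copies of $|x^i|$ and fewer than $i$ copies of $|x|$. We get
$$\limsup_{t\to\infty}|u_1(x^t)|^{1/t}\le(Ci^C)^{1/i}\|\lambda(x)\|.$$
Letting $i\to\infty$ gives condition (2).

*End of the proof of Theorem 1.7.* Theorem 6.1 gives the upper bound on the norm. By Corollary 1.6, $\mathrm{tr}\,\pi_n(\gamma)\to\mathbf 1_{\gamma=1}$ in probability. So $\|\pi_n(x)\|^{2t}$ is asymptotically at least the coefficient of $1$ in $(x^*x)^t$. The $2t$th root of this coefficient tends to $\|\lambda(x)\|$ as $t\to\infty$, which gives the lower bound. ∎

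## 7 One-relator groups with torsion

We prove Theorem 1.8. Assume that $w$ is cyclically reduced, put $k=p=|w|$, and let $\ell$ be as in Assumption 1.2.

For large $m$, Example 1.3(4) gives a subgroup of some finite index $i$ that satisfies Assumption 1.2 and has Euler characteristic $i(1-r+1/m)$. Counting its subgroups of index $\lfloor N/i\rfloor$ by Theorem 1.4 gives the lower bound. For the upper bound, it suffices to show that
$$\#\{\sigma\in S_N^r:w(\sigma)^m=1\}\le e^{O(N)}N^{rN-N/m}.\tag{7.1}$$

### Cells and short cycles

View a solution as an $N$-sheeted cover of the bouquet of $r$ circles. Each cycle of $w(\sigma)$, of length $d\mid m$, gives a closed path spelling $w^d$, which we call a *cell*. The cells pass at most $k$ times through each edge. Cut them into blocks of lengths between $\ell/2$ and $\ell$, regarding a cell shorter than $\ell$ as one block.

Let $\Lambda\ge4\ell$ be a constant depending on $w$, to be chosen below. A *short cycle* is an embedded cycle of length at most $\Lambda$. A block is *clean* if its distance from every short cycle exceeds $\ell$. A cell is *good* if it is longer than $\Lambda$ and at least half of its blocks are clean.

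Let $n$ be the number of good cells. Fix a maximal family of edge-disjoint short cycles, and let $n'$ be its size. If a cell is not good, at least a third of its steps lie within $3\Lambda$ of this family. So these cells have total length at most $C(w)n'$. For $m\ge C(w)$ we get
$$n+n'\ge N/m.\tag{7.2}$$

### A coloring

Color the blocks and label the edges at random, as in Section 3. Call an edge active if it is active in the sense of that section and its block of color $0$ is a clean block of a good cell.

The union of a clean block $B$ with any other block meeting it is a tree. As $w$ is not a proper power, the two blocks share fewer than $|w|$ edges. So (3.2) holds for every clean block of a good cell.

For a good cell with $\nu$ blocks, let $S$ be the sum of the $s_B$ over its blocks. Then $\mathbb E[S]\ge4\nu$. The variable $S$ depends on $O(\nu)$ independent choices, each of which changes it by $O(1)$. The bounded differences inequality gives
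$$\mathbb P(S<3\nu)\le e^{-c\nu}.$$
This event shares choices with the corresponding events of $O(\nu)$ other cells. All these constants are independent of $\Lambda$ and $m$, and $\nu\ge\Lambda/\ell$. For $\Lambda$ large, the Lovász local lemma [AS16], with weights $e^{-c\nu/2}$, therefore applies. It yields a coloring with $S\ge3\nu$ for every good cell. Fix such a coloring for each solution.

### Counting

From now on constants may depend on $m$. Start each good cell at the beginning of a block. Its *pattern* consists of the word that it spells, its blocks, their colors, and the positions and labels of the active edges in its blocks of color $0$. There are boundedly many patterns.

If $n_P$ cells have pattern $P$, let $V_{P,i}$ be the set of the $n_P$ vertices that they occupy at time $i$. The *record* of a solution consists of these sets, together with a starting vertex and the word read around each of the $n'$ chosen short cycles. We orient each such cycle so that its word begins with a positive letter. A record is a bounded collection of subsets of $[N]$, so there are $e^{O(N)}$ records. Fix one. It determines $n$, $n'$, and the initial vertices and letters of the active edges. Let $M$ be the number of active edges.

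No active edge lies on a short cycle, and the first edge of each chosen cycle is determined by its other edges. So the inactive edges can be placed in at most $N^{rN-M-n'}$ ways. Fix them too.

Identify each $V_{P,i}$ with $[n_P]$. The active edges are then specified by one permutation in $S_{n_P}$ for each active position in the blocks of color $0$ of each pattern $P$. There are at most $N^M$ tuples of such permutations. Split the variables into $\tau$ and $\tau'$ according to their labels.

In an actual solution, each block of $P$ defines an element of $S_{n_P}$, and the product of these elements is the identity. For a block of color $1$, this element can be computed from $\tau$ alone. For a block of color $2$, it can be computed from $\tau'$ alone. We extend these functions arbitrarily to the tuples for which the computation fails. For a block of color $0$, the element is a product of constants and the block's own variables.

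Expand the indicator of the equation for $P$ as $\frac1{n_P!}\sum_\psi\psi(1)\psi$. Split each $\psi$ into $\psi(1)^\nu$ products of matrix entries, and apply Lemma 3.1 to all patterns at once. The character $\psi$ receives the weight
$$\psi(1)^{1+\nu-S/2}\le\psi(1)^{-1},$$
because $S\ge3\nu$ and $\nu\ge4$. So the proportion of tuples satisfying all the equations is at most
$$\prod_P\frac{\zeta_{n_P}}{n_P!}\le e^{O(N)}N^{-n},$$
where we used $1/a!\le e^NN^{-a}$.

Altogether there are at most $e^{O(N)}N^{rN-n-n'}$ solutions. By (7.2), this proves (7.1). ∎

## 8 Open questions

**The dependence on $k$.** Our faces must be exponentially long in the number of faces along an edge. Is a length linear in $k$ enough? Our results do not reach a generic long relator on a fixed number of generators, where $k$ is proportional to the length.

**Torsion.** For $\langle x_1,\dots,x_r\mid w^m\rangle$ itself we have determined only the growth exponent. We expect that for large $m$ its local statistics follow the law of [PZ22], in which infinite dihedral subgroups are counted along with cyclic ones.

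**The next term.** Conjecture 7.1 of [PZ22] describes the leading term of $\mathbb E[\mathrm{fix}_\gamma(N)]-1$ through the subgroups in which $\langle\gamma\rangle$ is not a free factor. Its statement makes sense for the groups of Assumption 1.2. Does it hold for them?
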